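# RANK THREE BUNDLES AND THE LOCAL–GLOBAL PROBLEM FOR ZERO-CYCLES ON CUBIC SURFACES

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a geometrically rational surface over a number field. In 1981 Colliot-Thélène and Sansuc conjectured an exact sequence which computes the Chow group of zero-cycles of degree zero on $X$ from local data. Salberger proved it for conic bundles over the projective line. We prove it for all smooth cubic surfaces. The proof uses a moduli space of rank three bundles on $X$, which turns out to be birationally a double cover of a torus quotient of the Cayley plane. We deduce that Conjecture $(E_0)$ holds for all smooth cubic hypersurfaces of dimension at least two, and Conjecture $(E)$ for those having a rational point.

## §1. Introduction

**1.1. The characteristic homomorphism.** Let $X$ be a smooth projective geometrically rational surface over a field $k$ of characteristic zero, and $\bar X=X\otimes\bar k$. Denote by $A_0(X)\subset CH_0(X)$ the subgroup of classes of degree zero, and by $S$ the torus with character group $\operatorname{Pic}\bar X$. Bloch [B] and Colliot-Thélène and Sansuc [CTS1] studied a homomorphism
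$$\Phi:\ A_0(X)\to H^1(k,S),$$
which commutes with field extensions and with norms. We recall its definition in 2.1.

Let now $k$ be a number field, and put $X_v=X\otimes k_v$. The group $A_0(X_v)$ vanishes for almost all places $v$, and the Brauer–Manin pairing gives a complex
$$A_0(X)\to\bigoplus_v A_0(X_v)\to\operatorname{Hom}(H^1(k,\operatorname{Pic}\bar X),\mathbf Q/\mathbf Z).\tag{1.1}$$
*Conjecture A* of [CTS1] asserts that (1.1) is exact, and that $\Phi$ identifies the kernel of its first arrow with
$$\text{Ш}^1(k,S)=\operatorname{Ker}\Big(H^1(k,S)\to\prod_vH^1(k_v,S)\Big).$$

We will need two known results. The first is due to Colliot-Thélène [CT], the second to Salberger [Sa].

**1.2. Theorem.** *If $k$ is a number field or a completion of one, then $\Phi$ is injective.*

**1.3. Theorem.** *Conjecture A holds if $X$ is a conic bundle over $\mathbf P^1_k$.*

The map $\Phi$ sends (1.1), up to sign, to the exact sequence of Tate–Nakayama duality ([Mi], I.4):
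$$H^1(k,S)\to\bigoplus_vH^1(k_v,S)\to\operatorname{Hom}(H^1(k,\operatorname{Pic}\bar X),\mathbf Q/\mathbf Z).\tag{1.2}$$
In view of Theorem 1.2, a diagram chase shows that Conjecture A is equivalent to the following statement.

**(LG)** *If $\tau\in H^1(k,S)$ lies in $\Phi(A_0(X_v))$ for every $v$, then $\tau$ lies in $\Phi(A_0(X))$.*

The exactness of (1.1) is a case of Conjecture $(E_0)$, which concerns all smooth proper varieties. Conjecture $(E_1)$ says that a family of local zero-cycles of degree one orthogonal to the Brauer group implies the existence of a global zero-cycle of degree one. Conjecture $(E)$ of Colliot-Thélène, Sansuc, Kato and Saito contains both; see [W] for the formulations.

**1.4. Main results of the paper.** Theorem 1.3 applies to cubic surfaces containing a rational line. Harpaz and Wittenberg proved $(E)$ for homogeneous spaces of linear groups and for many fibrations [HW1], [HW2]. Tian proved the analogous local–global principle for rational surfaces over global function fields [T]. For cubic surfaces of Picard rank one over number fields, Conjecture A has, as far as we know, remained open, even for diagonal surfaces. We prove:

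**1.4.1. Theorem.** *For every smooth cubic surface $X$ over a number field $k$ there is an exact sequence*
$$0\to\text{Ш}^1(k,S)\to A_0(X)\to\bigoplus_vA_0(X_v)\to\operatorname{Hom}(H^1(k,\operatorname{Pic}\bar X),\mathbf Q/\mathbf Z),$$
*as predicted by Conjecture A.*

No assumption is made on the existence of local or global points.

**1.4.2. Theorem.** *For every smooth cubic hypersurface $X$ of dimension $\ge3$ over a number field, the map $A_0(X)\to\bigoplus_vA_0(X_v)$ is surjective.*

**1.4.3. Corollary.** *Every smooth cubic hypersurface of dimension $\geq 2$ over a number field satisfies $(E_0)$. It satisfies $(E)$ if and only if it satisfies $(E_1)$. In particular, it satisfies $(E)$ if it has a rational point.*

We do not prove $(E_1)$.

The difficulty lies at the prime 3, because a cubic surface acquires a line over an étale algebra of degree 27. In §2 we represent zero-cycles of degree three as second Chern classes of sheaves of rank three. We then express $\Phi$ through 27 determinants, which detect whether a sheaf is trivial on each of the 27 lines.

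In §3 we show that these determinants parametrize the cone over the Cayley plane, and that they determine a general sheaf up to duality. Hence, up to a double cover, the sheaves with a given value of $\Phi$ form a fibration in homogeneous spaces over a rational variety. The double cover is harmless at the prime 3, and in §4 we obtain a Hasse principle from [HW1]. In §5 we pass from cycles of degree three to arbitrary ones.

Several ingredients come from earlier work. Voisin [V] used vector bundles to study zero-cycles on cubic surfaces. Serganova and Skorobogatov ([SS], §3) showed that coordinatewise products of three points of a universal torsor over a cubic surface lie in the cone over the Cayley plane, after a normalization. Theorem 3.2(b) extends this from sums of three ideal sheaves to their deformations, which fill the cone. The description of bundles on the plane by Kronecker modules is that of Barth and Hulek [H]. The double cover reflects the known quadratic relation among semi-invariants of three $3\times3$ matrices [DD]. The auxiliary field extension in 5.4 follows Liang [L].

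## §2. A family of sheaves of rank three

**2.1. Notation.** In §§2–4, $X$ is a smooth cubic surface over a field $k$ of characteristic zero. Let $\Lambda$ be the set of lines on $\bar X$, and $U\subset X$ the complement to their union. Fix a reduced section $h\subset U$ of $X$ by a $k$-line of $\mathbf P^3$. We use the same letter for its class in $CH_0(X)$.

The exact sequence
$$0\to\bar k[U]^*/\bar k^*\to\mathbf Z^\Lambda\to\operatorname{Pic}\bar X\to0$$
is dual to an exact sequence of tori
$$1\to S\to P\overset{\pi}{\to}T\to1.$$
Here $P$ is the group of units of the étale algebra of degree 27 defined by $\Lambda$. So for every field $F\supset k$ the boundary map $\partial:T(F)\to H^1(F,S)$ is surjective, with kernel $\pi(P(F))$.

A zero-cycle $z$ of degree zero on $U_F$ defines a point $\langle z\rangle\in T(F)$, at which the character $u\in\bar k[U]^*/\bar k^*$ takes the value $u(z)$. Up to a universal sign, which we ignore, one has $\Phi(z)=\partial\langle z\rangle$ (see [CTS1]).

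**2.2. Definition.** *A coherent sheaf $E$ on $\bar X$ is admissible if:*

*(a) $E$ is torsion free of rank $3$, with $c_1=0$, $\deg c_2=3$, and $H^i(E)=0$ for all $i$;*

*(b) $E$ is locally free along the $27$ lines, and trivial on all of them with at most one exception.*

These conditions are open in flat families and Galois invariant. The sum of the ideal sheaves of any three points of $\bar U$ is admissible.

**2.3. Plane models.** Let $\sigma:\bar X\to\mathbf P(V)$, $\dim V=3$, blow down six skew lines $e_1,\dots,e_6$ to points represented by vectors $p_i\in V$. The other lines come from the lines $l_{ij}$ through $p_i,p_j$, and from the conics $c_i$ through the five points $p_j$, $j\ne i$.

Let $E$ be admissible and trivial on all $e_i$. Then $E=\sigma^*E'$, where $E'$ is torsion free and has no cohomology. The sheaf $E'$ is trivial on some $l_{ij}$, hence on a general line, so $\operatorname{Hom}(E',\mathcal O(-1))=0$. It follows that $E'(-1)$ and $E'(-2)$ have cohomology only in degree one, of dimension 3.

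Beilinson's spectral sequence ([OSS], II.3.1; [H]) therefore reduces to a resolution
$$0\to H^1(E'(-2))\otimes\mathcal O(-1)\to H^1(E'(-1))\otimes\Omega^1(1)\to E'\to0.\tag{2.1}$$
The first arrow is given by the multiplication maps $A(l):H^1(E'(-2))\to H^1(E'(-1))$, $l\in V^*$. After a choice of bases, $A$ is a point of the 27-dimensional space
$$R=\operatorname{Hom}(V^*,\operatorname{Mat}_3(\bar k)).$$
We write $E=E_A$. The resolution is functorial and commutes with base change. Thus the stack of admissible sheaves trivial on all $e_i$ is $[R_\sigma/G]$, where $G=GL_3\times GL_3$ and $R_\sigma\subset R$ is open.

Restrict (2.1) to a line or to a smooth conic, identify this curve with $\mathbf P^1$, twist by $\mathcal O_{\mathbf P^1}(-1)$ and take $H^1$. For the line $l=0$ we get the matrix $A(l)$. On the conic $x_0x_2=x_1^2$ the bundle $\Omega^1(1)$ becomes $\mathcal O_{\mathbf P^1}(-1)^2$, and we get, up to signs,
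$$\begin{pmatrix}A(x_0)&A(x_1)\\A(x_1)&A(x_2)\end{pmatrix}.\tag{2.2}$$
The sheaf $E'$ is trivial on the curve exactly when the corresponding matrix is invertible.

Denote by $w_L(A)$ the determinant so obtained for $L=l_{ij}$ or $c_i$, and put $w_{e_i}=1$. This defines a polynomial map
$$w:\ R\to\bar k^\Lambda.$$

The 21 nonconstant polynomials $w_L$ are irreducible. For lines this is clear. For conics, put $A_i=A(x_i)$. The determinant of (2.2) equals $\det A_0\cdot\det(A_2-A_1A_0^{-1}A_1)$, so it is irreducible on the set $\det A_0\neq0$. It is not divisible by $\det A_0$, as one sees by taking $A_0=0$, $A_1=1$. Restriction to diagonal $A$ shows that no two of the $w_L$ are proportional.

The arrow in (2.1) fails to be injective on some fibre only for $A$ in a set of dimension $\le 25$. Indeed, a point of the plane and a kernel line depend on 4 parameters and impose 6 linear conditions on $A$. Consequently,
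$$\operatorname{codim}(R\setminus R_\sigma)\ge2.\tag{2.3}$$

Every admissible sheaf is of the form $E_A$ for a suitable $\sigma$, so these sheaves form a bounded family. Fix $\nu$ such that all of them are $\nu$-regular, and fix $s>h^0(E(\nu))$. Let $Q$ be the open subscheme of the Quot scheme over $k$ which parametrizes the admissible quotients $\mathcal O(-\nu)^s\to E$ inducing a surjection onto $H^0(E(\nu))$. Let $\mathcal E$ be the universal quotient, with fibres $E_q$.

For $L\in\Lambda$, let $D_L\subset\bar Q$ be the determinantal divisor of the complex $R\,\mathrm{pr}_*(\mathcal E\otimes\mathcal O_L(-1))$. Its points correspond to the sheaves which are nontrivial on $L$. Put
$$Q_\sigma=\bar Q\setminus\bigcup_iD_{e_i},\qquad Q^\circ=Q\setminus\bigcup_LD_L.$$

**2.4. Lemma.** *(a) The variety $Q$ is smooth and geometrically integral, and $\bar Q$ is stably rational. Invertible functions on $Q_\sigma$, hence on $\bar Q$, are constant.*

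*(b) The correspondence $c_2(\mathcal E)$ defines an injective homomorphism $\lambda:\operatorname{Pic}\bar X\to\operatorname{Pic}\bar Q$ with cokernel $\mathbf Z$, and $\lambda(L)=[D_L]$.*

**Proof.** Choosing bases in (2.1) gives a $G$-torsor $\tilde Q_\sigma\to Q_\sigma$. Its total space is open in the vector bundle over $R_\sigma$ with fibres $H^0(E_A(\nu))^s$. The complement has codimension $\ge2$ by the choice of $s$. By (2.3), $\tilde Q_\sigma$ is a smooth rational variety with only constant units and with trivial Picard group.

Hence $Q_\sigma$ is smooth and integral, has only constant units, and $\operatorname{Pic}Q_\sigma$ is the character group $\mathbf Z^2$ of $G$. It is stably rational because $G$-torsors are locally trivial in the Zariski topology. The sets $Q_\sigma$ cover $\bar Q$ and all contain the nonempty set $\bar Q^\circ$. This proves (a).

If $\sigma$ does not contract $L$, then $D_L$ lies in $Q_\sigma$ and is given there by $w_L=0$. So each $D_L$ is a prime divisor, and there is an exact sequence
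$$0\to\bigoplus_i\mathbf Z\,[D_{e_i}]\to\operatorname{Pic}\bar Q\to\mathbf Z^2\to0.$$
In particular, $\operatorname{Pic}\bar Q$ is torsion free. Since $c_1(\mathcal E)$ comes from $Q$, the Grothendieck–Riemann–Roch theorem gives
$$[D_L]=\mathrm{pr}_*\big(c_2(\mathcal E)\cdot(\bar Q\times L)\big).$$
Finally, $e_1,\dots,e_6,l_{12}$ form a basis of $\operatorname{Pic}\bar X$. The image of $D_{l_{12}}$ in $\mathbf Z^2$ is the ratio of the two determinant characters, which is a primitive vector. This proves (b). Q.E.D.

**2.5. Proposition.** *There are a $k$-morphism $\theta:Q^\circ\to T$ and a dense open subset $Q'\subset Q^\circ$ with the following properties.*

*(a) If a character $u$ of $T$ corresponds to a unit with divisor $\sum r_LL$, then $u\circ\theta$ has divisor $\sum r_LD_L$ on $\bar Q$.*

*(b) For every field $F\supset k$ and every $q\in Q'(F)$,*
$$\partial\theta(q)=\Phi(c_2(E_q)-h).$$

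*(c) For each $\sigma$ there is $d\in P(\bar k)$ such that $\theta(q)=\pi(d\cdot w(A))$ whenever $q\in Q^\circ(\bar k)$ and $E_q\cong E_A$.*

**Proof.** By the moving lemma, $c_2(\mathcal E)$ is represented by a cycle $\Gamma$ on $Q\times X$ with no component in $Q\times(X\setminus U)$. Put $\Gamma^*L=\mathrm{pr}_*(\Gamma\cdot(\bar Q\times L))$.

By Lemma 2.4, $\Gamma^*L-D_L$ is the divisor of a function $g_L$. Since units on $\bar Q$ are constant, Hilbert's Theorem 90 allows us to choose the family $g=(g_L)$ in $P(k(Q))$. Define a rational map
$$\theta(q)=\langle\Gamma_q-h\rangle\cdot\pi(g(q))^{-1}.$$
The function $q\mapsto u(\Gamma_q)$ is the norm of $u$ along $\Gamma$, so its divisor is $\sum r_L\Gamma^*L$. This gives (a), and shows that $\theta$ is regular on $Q^\circ$.

Property (b) holds on any open set over which $g$ is invertible and the components of $\Gamma$ are finite, flat and contained in $Q\times U$.

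The product $\prod w_L^{r_L}$ is $G$-invariant, because $\sum r_LL\sim0$. As a function on $Q_\sigma$ it has the same divisor as $u\circ\theta$, so their ratio is constant. These constants define a point of $T(\bar k)$, and any lift $d$ of it satisfies (c). Q.E.D.

## §3. The Cayley plane

**3.1. Setup.** Let $a,b$ be column vectors of length 6, and $m$ a skew-symmetric $6\times6$ matrix. Put $m^*_{ij}=\partial\operatorname{Pf}(m)/\partial m_{ij}$. Cartan's cubic form in 27 variables is
$$C(a,m,b)=\operatorname{Pf}(m)-a^{t}mb.$$
Its singular locus $\mathcal C\subset\mathbf A^{27}$ is given by
$$ma=0,\qquad mb=0,\qquad a_ib_j-a_jb_i=m^*_{ij}.\tag{3.1}$$

We use the following classical facts (see [SV], Chapters 5 and 7). The variety $\mathcal C$ is the affine cone over the Cayley plane. It is geometrically irreducible of dimension 17, and rational over $\mathbf Q$. Its stabilizer in $GL_{27}$ is the group of similitudes of $C$, which is an extension of $\mathbf G_m$ by the split simply connected group of type $E_6$.

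Denote by $N\subset T$ the closure of $\theta(Q^\circ)$. Let $M$ be a sufficiently small dense open subscheme of the moduli space of simple admissible sheaves [AK].

**3.2. Theorem.** *(a) A general admissible sheaf is simple and locally free, and its dual is admissible. The map $\theta$ induces a dominant map $M\to N$ of degree two between varieties of dimension $10$. The corresponding birational involution $\iota$ of $M$ is $E\mapsto E^\vee$.*

*(b) After multiplying the coordinates by nonzero constants, the closure of $\pi^{-1}(\bar N)$ in $\bar k^\Lambda$ becomes $\mathcal C$.*

We work over $\bar k$ and fix $\sigma$. Part (a) will follow from two claims.

**3.2.1. Claim.** *One has $w(A^t)=w(A)$. If $A$ is general, then its endomorphisms are scalar, $A$ and $A^t$ lie in different $G$-orbits, and every $A'$ with $w(A')=w(A)$ lies in one of these two orbits.*

**3.2.2. Claim.** *If $A$ is general, then $E_A^\vee\cong E_{A^t}$.*

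Indeed, by Proposition 2.5(c), $\theta$ takes equal values at $E_A$ and $E_{A'}$ exactly when $w(A')\in S\cdot w(A)$. An element of $S$ which fixes the coordinates $w_{e_i}=1$ multiplies the coordinates $w_{l_{ij}}$ by some $c$, and the coordinates $w_{c_i}$ by $c^2$. Multiplying $A$ by $c^{1/3}$ has the same effect. So the two claims identify the general fibre of $M\to N$ with $\{E,E^\vee\}$. Finally, $\dim M=27-17=10$.

**Proof of Claim 3.2.1.** The equality $w(A^t)=w(A)$ is clear from (2.2).

Suppose that $w(A')=w(A)$. The ternary cubic $l\mapsto\det A(l)$ is determined by its values at the 15 points $l_{ij}$ of the dual plane, since each of six distinct lines contains five of them. So $\det A'(l)=\det A(l)$ for all $l$.

Choose coordinates in which $c_1$ is the conic $x_0x_2=x_1^2$, and put $B_i=A_0^{-1}A_i$. The functions
$$\det(y_0+y_1B_1+y_2B_2),\qquad\det(B_2-B_1^2)\tag{3.2}$$
are then the same for $A$ and $A'$. After conjugation we may assume that $B_1=B_1'=\operatorname{diag}(\beta_1,\beta_2,\beta_3)$, with distinct $\beta_i$.

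Write $B_2=(b_{ij})$, and let $\mu_i$ be its principal minor obtained by deleting the $i$-th row and column. For a diagonal matrix $\delta$,
$$\det(B_2+\delta)=\det B_2+\sum_i\delta_i\mu_i+\sum_i b_{ii}\prod_{j\ne i}\delta_j+\delta_1\delta_2\delta_3.$$
Taking $\delta=y_0+y_1B_1$, we recover from (3.2) all $b_{ii}$, as well as $\det B_2$, $\sum\mu_i$ and $\sum\beta_i\mu_i$. Taking $\delta=-B_1^2$, we recover $\sum\beta_i^2\mu_i$, and hence all $\mu_i$.

Thus we know the products $b_{ij}b_{ji}$. We also know the sum and the product of
$$\gamma=b_{12}b_{23}b_{31},\qquad\gamma'=b_{21}b_{32}b_{13}.$$
For general $A$ all $b_{ij}$ are nonzero and $\gamma\ne\gamma'$. In this case the numbers $b_{ii}$, $b_{ij}b_{ji}$ and $\gamma$ determine $B_2$ up to diagonal conjugation, while transposition interchanges $\gamma$ and $\gamma'$. A matrix commuting with $B_1$ is diagonal, and it commutes with $B_2$ only if it is scalar. The claim follows.

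**Proof of Claim 3.2.2.** For general $A$, the sheaf $E_A$ is locally free and trivial on all lines. Dualizing (2.1), we identify $H^0(E_A^\vee)$ with the space of triples of row vectors $(y_0,y_1,y_2)$ satisfying $y_iA_j=y_jA_i$.

We may assume $A_0=1$. Then $y_i=y_0A_i$ and $y_0[A_1,A_2]=0$. The commutator of two general $3\times 3$ matrices is invertible: take a diagonal matrix with distinct entries and a cyclic permutation matrix. So $H^0(E_A^\vee)=0$.

Also $H^2(E_A^\vee)=0$ by Serre duality, and $\chi(E_A^\vee)=0$. Hence $E_A^\vee$ is admissible. By Serre duality on the plane, its multiplication maps in (2.1) are the transposes of those of $E_A$.

**3.3. Proof of Theorem 3.2(b).** Let $Z_1$ be the closure of $w(R)$, and $Z$ the closure of $S\cdot Z_1$. By Proposition 2.5(c), it suffices to identify $Z$ with $\mathcal C$. By part (a), $Z$ is irreducible of dimension $10+7=17$, and $\dim Z_1=11$.

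Put $[ijr]=\det(p_i,p_j,p_r)$, and take $\det(p_i,p_j,\,\cdot\,)$ as the equation of $l_{ij}$. We use the coordinates
$$a_i=w_{e_i},\qquad m_{ij}=w_{l_{ij}}\Big/\prod_{r\ne i,j}[ijr],\qquad b_i=w_{c_i}.$$
The matrix $m$ is skew-symmetric, and $a_i=1$ on $Z_1$.

*Step 1: equations.* By Lagrange interpolation, a binary cubic form $\varphi$ and five pairwise nonproportional vectors $v_j$ satisfy
$$\sum_j\varphi(v_j)\Big/\prod_{r\ne j}\det(v_j,v_r)=0.\tag{3.3}$$
Apply this to $\varphi(v)=\det A(\det(p_i,v,\,\cdot\,))$ on $V/\bar kp_i$. We find that on $Z_1$ all row sums of $m$ vanish. Such matrices form a vector space of dimension 10.

Next consider the pencil of conics through the four points $p_r$, $r\ne i,j$. Let $x_0,x_1$ be independent linear forms vanishing at one of these points. The members of the pencil can be written as
$$\det\mu,\qquad\mu=\begin{pmatrix}x_0&y_0\\x_1&y_1\end{pmatrix},$$
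where the linear forms $y_0,y_1$ depend linearly on the member. Apply $A$ to the entries of $\mu$. The determinant of the resulting $6\times6$ matrix is a cubic form on the pencil.

For a smooth member, constant row and column operations reduce $\mu$ to the symmetric shape used in (2.2). For a pair of lines, they make $\mu$ triangular, with the two lines on the diagonal. The pencil contains $c_i$, $c_j$ and three pairs of lines. So (3.3) gives a relation on $Z_1$:
$$\alpha_{ij}b_j-\alpha_{ji}b_i=F_{ij}(m).\tag{3.4}$$
Here $F_{ij}$ is a linear combination of the three products of two entries of $m$ which together involve all four indices other than $i,j$. All five coefficients in (3.4) are nonzero constants.

*Step 2: normalization.* Since $\dim Z_1=11$, two distinct points of $Z_1$ have the same $m$. The difference $\delta$ of their $b$-coordinates satisfies $\alpha_{ij}\delta_j=\alpha_{ji}\delta_i$, so all $\delta_i$ are nonzero. Replacing $b_i$ by $b_i/\delta_i$ and rescaling $F_{ij}$, we bring (3.4) to the form
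$$b_j-b_i=F_{ij}(m).$$
A point of $Z_1$ is now determined by $(m,b_1)$. Counting dimensions, we see that $m$ runs through a dense set of skew matrices with zero row sums. Hence
$$F_{12}+F_{23}+F_{31}=0\tag{3.5}$$
on all such matrices.

*Step 3: Pfaffians.* Put $n_4=m_{56}$, $n_5=m_{64}$, $n_6=m_{45}$, and write, summing over $r=4,5,6$,
$$F_{12}=\sum\xi_rm_{3r}n_r,\qquad F_{23}=\sum\eta_rm_{1r}n_r,\qquad F_{31}=\sum\zeta_rm_{2r}n_r.$$
On matrices with zero row sums, the nine functions $m_{1r},m_{2r},n_r$ are independent. The sum $m_{1r}+m_{2r}+m_{3r}$ equals $n_6-n_5$, $n_4-n_6$, $n_5-n_4$ for $r=4,5,6$ respectively. Therefore (3.5) gives $\xi_r=\eta_r=\zeta_r$ and
$$\xi_4n_4(n_6-n_5)+\xi_5n_5(n_4-n_6)+\xi_6n_6(n_5-n_4)=0.$$
So all nine coefficients equal one constant $\kappa\neq0$. This means that $F_{ij}=\kappa m^*_{ij}$ for $i,j\in\{1,2,3\}$.

The same argument applies to every triple of indices, and triples sharing a pair give the same $\kappa$. Rescaling $b$, we may assume $\kappa=1$.

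*Step 4.* The equations $ma=0$ and $a_ib_j-a_jb_i=m^*_{ij}$ hold on $Z_1$. Each of them is homogeneous for $S$, its weight being the class of a pencil of conics on $\bar X$. So they hold on $Z$.

At a general point of $Z$ we have $a\ne0$. Hence $\operatorname{Pf}(m)=0$ and $mm^*=0$, that is, $(ma)b^t-(mb)a^t=0$. This gives $mb=0$. Thus $Z\subset\mathcal C$, and both varieties are irreducible of dimension 17. Q.E.D.

## §4. A Hasse principle for representable classes

**4.1. Definition.** *Let $F\supset k$ be a field. A class in $H^1(F,S)$ is representable if it equals $\partial\theta(q)$ for some $q\in Q'(F)$.*

By Proposition 2.5(b), representable classes lie in $\Phi(A_0(X_F))$. The goal of this section is the following result.

**4.2. Theorem.** *Let $k$ be a totally imaginary number field, and let $\tau\in H^1(k,S)$ be representable over every completion of $k$. Then $n\tau\in\Phi(A_0(X))$ for some integer $n$ prime to $3$.*

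The arithmetic input is a theorem of Harpaz and Wittenberg ([HW1], Theorem 1.4), in the following form.

**(HW)** *Let $W$ be a smooth proper irreducible variety over a number field $k$, with a dominant morphism to $\mathbf P^r_k$. Suppose that the generic fibre is birational to a homogeneous space of a connected linear algebraic group, with connected geometric stabilizers. Then $W$ satisfies $(E)$.*

We will use only one consequence of $(E)$. If $(z_v)$ is a family of local zero-cycles on $W$ of common degree $d$, orthogonal to $\operatorname{Br}W$, then $W$ has a zero-cycle of degree congruent to $d$ modulo 3.

Choose $t\in T(k)$ with $\partial t=\tau$, and put
$$Q_t=\{(q,y)\in Q'\times P\ |\ \theta(q)=t\,\pi(y)\}.$$
This is an $S$-torsor over $Q'$. It has an $F$-point if and only if $\tau_F$ is representable. We need three lemmas about it.

**4.3. Lemma.** *The unramified Brauer group of $Q_t$, modulo the image of $\operatorname{Br}k$, is killed by $2$.*

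**Proof.** Locally on $Q$, the divisors $D_L$ have a Galois equivariant system of equations $\delta=(\delta_L)$. Substituting $y=\delta y'$ turns the equation of $Q_t$ into $\theta\,\pi(\delta)^{-1}=t\,\pi(y')$. By Proposition 2.5(a), the left hand side is a regular map to $T$. These pieces glue to an $S$-torsor $\mathcal T\to Q$ of type $\pm\lambda$, containing $Q_t$ as a dense open subset.

There is a standard exact sequence ([CTS2], 2.1):
$$0\to\bar k[\mathcal T]^*/\bar k^*\to\operatorname{Pic}\bar X\overset{\lambda}{\to}\operatorname{Pic}\bar Q\to\operatorname{Pic}\bar{\mathcal T}\to0.$$
By Lemma 2.4, $\bar{\mathcal T}$ has only constant units, and $\operatorname{Pic}\bar{\mathcal T}\cong\mathbf Z$ as a group.

Moreover, $\bar{\mathcal T}$ is stably rational, so every unramified Brauer class vanishes over $\bar k$. By the Hochschild–Serre spectral sequence, the group in question embeds into $H^1(k,\operatorname{Pic}\bar{\mathcal T})$. This group is killed by 2. Q.E.D.

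Let $Z_t$ be the closure of $\{y\in P\,|\,t\,\pi(y)\in N\}$ in the affine space $\mathbf A^{27}_k\supset P$ underlying the étale algebra of 2.1.

**4.4. Lemma.** *If $k$ is a totally imaginary number field, then $Z_t$ is $k$-rational.*

**Proof.** By Theorem 3.2(b), the pair $(\mathbf A^{27},Z_t)$ is a form of $(\mathbf A^{27},\mathcal C)$. Such forms are classified by $H^1(k,\cdot)$ of the group of similitudes of $C$. This set is trivial, because $H^1(k,\mathbf G_m)=1$, and because $H^1(k,\cdot)$ of a simply connected group of type $E_6$ is trivial by Harder's theorem ([PR], Theorem 6.6). So $Z_t\cong\mathcal C$ over $k$. Q.E.D.

**4.5. Lemma.** *If $k$ is a totally imaginary number field, there are a smooth projective variety $W$ satisfying $(E)$ and a dominant rational map $Q_t\times\mathbf P^r\dashrightarrow W$ of degree two, for some $r$.*

**Proof.** Put $M_t=\{(E,y)\in M\times P\,|\,\theta(E)=t\,\pi(y)\}$. This is an $S$-torsor over $M$, so it is geometrically integral. Let $K=k(M_t)$ and $K_0=k(Z_t)$. By Theorem 3.2(a), $K/K_0$ is a quadratic extension. Its nontrivial automorphism is $\iota(E,y)=(E^\vee,y)$.

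Let $B$ be the generic fibre of the natural rational map $Q\times_TP\dashrightarrow M_t$, where $P$ maps to $T$ by $y\mapsto t\,\pi(y)$. Thus $K(B)=k(Q_t)$. The geometric points of $B$ are the surjections from a fixed $s$-dimensional space onto $H^0(E(\nu))$, taken up to scalars, where $E$ is the geometric generic sheaf. So $B$ is a homogeneous space of $GL_s$ with connected geometric stabilizers. Over any field over which $E$ is defined, $B$ is an open subset of a projective space.

The Weil restriction $R_{K/K_0}B$ is a homogeneous space of $R_{K/K_0}GL_s$, again with connected geometric stabilizers. Let $W$ be a smooth projective $k$-model of its function field. By Lemma 4.4 we may choose $W$ with a morphism to $\mathbf P^{17}_k$ whose generic fibre is birational to $R_{K/K_0}B$. Then $W$ satisfies $(E)$ by (HW).

We have
$$(R_{K/K_0}B)\otimes_{K_0}K=B\times_K\iota^*B.$$
The sheaf $E$ is defined over $K(B)$, and therefore so is $E^\vee$. Hence $\iota^*B$ becomes an open subset of a projective space over $K(B)$. The function field of $B\times_K\iota^*B$ is thus purely transcendental over $k(Q_t)$. It is also a quadratic extension of $k(W)$. Q.E.D.

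**4.6. Proof of Theorem 4.2.** By assumption, the smooth variety $Q_t$ has points over every $k_v$, and these points are Zariski dense. So $W$ has a point $x_v$ over every $k_v$.

Let $\alpha\in\operatorname{Br}W$. By Lemma 4.3, the pullback of $2\alpha$ to $Q_t\times\mathbf P^r$ comes from $\operatorname{Br}k$. Taking corestriction, we see that $4\alpha$ comes from $\operatorname{Br}k$. Therefore the family $(4x_v)$ is orthogonal to $\operatorname{Br}W$, and $W$ has a zero-cycle of degree prime to 3.

Move this cycle into an open set over which the map of Lemma 4.5 is a finite étale double cover. We obtain a point of $Q_t$ over an extension $F/k$ of degree $n$ prime to 3. Then $\tau_F\in\Phi(A_0(X_F))$, and taking the norm gives $n\tau\in\Phi(A_0(X))$. Q.E.D.

## §5. From cycles of degree three to arbitrary cycles

**5.1. Cubic classes.** Let $X$ be a smooth cubic hypersurface of dimension $\ge2$ over a field $F$ of characteristic zero. Let $U\subset X$ be a dense open subset, and $h$ the class of a section by a line. By a *cubic class* we mean an element
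$$N_{F''/F}(x)-h\in A_0(X),$$
where $F''$ is an étale $F$-algebra of degree three and $x\in U(F'')$. For instance, $x_1+x_2+x_3-h$ is a cubic class for any $x_i\in U(F)$.

We will use Kollár's theorem ([K], Corollary 1.5): on a smooth proper geometrically rationally connected variety over a local field of characteristic zero, the $R$-equivalence classes are open. In particular, the rational equivalence class of a point is locally constant.

**5.2. Lemma.** *The group $A_0(X)$ is generated by the norms of cubic classes from finite extensions of $F$.*

**Proof.** Let $A'$ be the subgroup generated by these norms. Let $z=\sum n_xx$ be a cycle of degree zero, which we may assume to be supported in $U$. Then
$$3z=\sum n_xN_{F(x)/F}(3x-h)\in A'.$$

Choose a finite Galois extension of $F$ splitting all points of $z$, and let $F_1$ be the fixed field of a Sylow 3-subgroup. Every point $x$ of $z_{F_1}$ has degree $3^e$ for some $e$.

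If $e\ge1$, then $F_1(x)$ has a subfield of index three containing $F_1$. So $x-3^{e-1}h$ is the norm of a cubic class.

The coefficients of the points with $e=0$ have a sum divisible by 3. If $o$ is one of these points, then $3o-h$ is a cubic class, and so is $x+2o-h$ for each of the others. Their difference is $x-o$.

Thus $z_{F_1}$ is a combination of norms of cubic classes, and $[F_1:F]z\in A'$. Since $[F_1:F]$ is prime to 3, we get $z\in A'$. Q.E.D.

We return to a cubic surface $X$ over a number field $k$, with the notation of §2. The objects $Q',\theta,h$ are constructed once over $k$, and used over all its extensions.

**5.3. Lemma.** *Let $F\supset k$ be a local field. The image under $\Phi$ of any cubic class on $X_F$ is representable. In particular, $0\in H^1(F,S)$ is representable.*

**Proof.** Given $x\in U(F'')$, let $E$ be the direct image on $X_F$ of the ideal sheaf of $x$ on $X_{F''}$. Geometrically, $E$ is a sum of three ideal sheaves of points of $U$. So it is admissible, and $c_2(E)=N_{F''/F}(x)$. Choose $q_0\in Q(F)$ with $E_{q_0}\cong E$.

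The class $c_2(\mathcal E)$ extends to a correspondence between $X$ and a smooth compactification of $Q$. This compactification is geometrically rationally connected by Lemma 2.4. By Kollár's theorem, $c_2(E_q)=c_2(E)$ in $CH_0(X_F)$ for all $q\in Q(F)$ close to $q_0$. Since $Q$ is smooth, we can choose such a $q$ in $Q'(F)$. It remains to apply Proposition 2.5(b).

For the last assertion, take the point $x$ defined by $h$. Q.E.D.

**5.4. Proof of Theorem 1.4.1.** We prove (LG). Let $\tau\in H^1(k,S)$ lie in $\Phi(A_0(X_v))$ for all $v$.

*Step 1: reductions.* Over the field of definition of any of its lines, $X$ is a conic bundle over $\mathbf P^1$. So (LG) holds over each of these fields by Theorem 1.3. Taking norms and summing over the Galois orbits in $\Lambda$, we get
$$27\tau\in\Phi(A_0(X)).$$
It therefore suffices to find $n$ prime to 3 with $n\tau\in\Phi(A_0(X))$. For this purpose we may replace $k$ by $k(\sqrt{-1})$. We assume from now on that $k$ is totally imaginary.

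*Step 2: an auxiliary extension.* Let $\Sigma$ be a nonempty finite set of finite places outside which $\tau_v=0$. By Lemmas 5.2 and 5.3, for $v\in\Sigma$ we can write
$$\tau_v=\sum_i\operatorname{Cor}_{F_{v,i}/k_v}\tau_{v,i},$$
where $F_{v,i}/k_v$ are finite extensions and $\tau_{v,i}\in H^1(F_{v,i},S)$ are representable. No negative coefficients are needed, because $H^1(k_v,S)$ is a torsion group. Adding terms with $F_{v,i}=k_v$ and $\tau_{v,i}=0$, we may assume that $\sum_i[F_{v,i}:k_v]$ is an integer $d$ independent of $v$.

Let $k_\Lambda$ be the splitting field of the 27 lines, and $v_0\notin\Sigma$ a finite place which splits completely in it. By weak approximation and Krasner's lemma, there is an extension $k'/k$ of degree $d$ such that $k'\otimes k_{v_0}$ is a field and
$$k'\otimes k_v\cong\prod_iF_{v,i}\qquad(v\in\Sigma).$$
The condition at $v_0$ makes $k'$ linearly disjoint from $k_\Lambda$. Since $\operatorname{Pic}\bar X$ is torsion free, restriction is then an isomorphism
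$$H^1(k,\operatorname{Pic}\bar X)\cong H^1(k',\operatorname{Pic}\bar X).\tag{5.1}$$

*Step 3.* Consider the family of local classes over $k'$ which equals $\tau_{v,i}$ at the places above $\Sigma$ and $0$ elsewhere. Its corestriction is the family $(\tau_v)$, which is orthogonal to $H^1(k,\operatorname{Pic}\bar X)$. By (5.1) and the projection formula, our family is orthogonal to $H^1(k',\operatorname{Pic}\bar X)$. By (1.2) it comes from a class $\tau'\in H^1(k',S)$.

The class $\tau'$ is representable over every completion of $k'$. The class $\tau-\operatorname{Cor}_{k'/k}\tau'$ vanishes at every place of $k$, so it is representable over every completion of $k$. Theorem 4.2, applied over $k'$ and over $k$, gives integers $n_1,n_2$ prime to 3 with
$$n_1\tau'\in\Phi(A_0(X_{k'})),\qquad n_2(\tau-\operatorname{Cor}_{k'/k}\tau')\in\Phi(A_0(X)).$$
Hence $n_1n_2\tau\in\Phi(A_0(X))$. Q.E.D.

**5.5. Proof of Theorem 1.4.2.** Here too $A_0(X_v)=0$ for almost all $v$ [KS]. Fix a place $v$, a finite extension $F/k_v$, and a cubic class $\xi=N_{F''/F}(x)-h$ on $X_F$. By Lemma 5.2, it suffices to find a global class which equals $N_{F/k_v}\xi$ at $v$ and vanishes at all other places.

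By Kollár's theorem we can move $x$ slightly without changing $\xi$. We may thus assume that its three geometric points are in general position. Then $x$ lies in a linear subspace $\Pi\cong\mathbf P^3$, defined over $F$, which cuts out a smooth cubic surface on $X_F$. Choose a finite extension $k'/k$ with a place $v'|v$ such that $k'_{v'}\cong F$.

The geometric monodromy group of the family of smooth surface sections of $X$ is the full Weyl group $W(E_6)$. Indeed, the vanishing cycles of a Lefschetz pencil on a smooth threefold section are roots spanning the lattice $E_6$. By Hilbert's irreducibility theorem with weak approximation [E], there is a subspace $\Pi'$ over $k'$, arbitrarily close to $\Pi$ at $v'$, such that $Y=X\cap\Pi'$ is smooth and the Galois group of its lines is $W(E_6)$.

For this surface $H^1(k',\operatorname{Pic}\bar Y)=0$. To see this, note that a cocycle of $W(E_6)$ takes each simple reflection to an integral multiple of its root. Since $\operatorname{Pic}\bar Y$ maps onto the dual of the root lattice, the cocycle agrees with a coboundary on these six generators.

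If $\Pi'$ is close enough to $\Pi$, the implicit function theorem gives a point of $Y(F'')$ close to $x$. So $\xi$ comes from a class in $A_0(Y_{v'})$. By Theorem 1.4.1, some $z\in A_0(Y)$ has this class at $v'$ and vanishes at all other places of $k'$. The image of $z$ in $A_0(X)$ has the required properties. Q.E.D.

**5.6. Proof of Corollary 1.4.3.** The first assertion restates the results just proved, and $(E)$ always implies $(E_1)$ [W].

Assume $(E_1)$. For rationally connected varieties, $(E)$ says that every family $(z_v)$ of local classes orthogonal to $\operatorname{Br}X$ comes from $CH_0(X)$, modulo norms from $\mathbf C$ at the infinite places ([HW2], Rappel 1.3).

Orthogonality to $\operatorname{Br}k$ shows that the $z_v$ have a common degree $d$, after a correction by such norms. If $3\mid d$, subtract $(d/3)h$. Otherwise some integral combination of $(z_v)$ and $h$ has degree one. Then $X$ has a zero-cycle of degree one, and we subtract $d$ times this cycle. In both cases we are left with a family of degree zero, to which $(E_0)$ applies. Q.E.D.

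**5.7. Remarks.** (a) Alexeev and Schreieder [AS] proved that a smooth cubic surface with a zero-cycle of degree one has a rational point. So $(E_1)$ for cubic surfaces would imply that the Brauer–Manin obstruction is the only obstruction to the Hasse principle for them. Our sheaves all have second Chern class of degree three, and give no information on this problem.

(b) Let $X$ be a del Pezzo surface of degree two, and let $\tau$ satisfy the hypothesis of (LG). Over the field of definition of each of the 56 exceptional curves, $X$ blows down to a cubic surface. Theorem 1.4.1 gives $56\tau\in\Phi(A_0(X))$. Over the field of definition of each of the 576 sets of seven disjoint exceptional curves, $\operatorname{Pic}\bar X$ is a permutation module, so $576\tau=0$. Hence $8\tau\in\Phi(A_0(X))$, and Conjecture A holds for $X$ up to 2-primary torsion.

**Question.** Are there moduli spaces of sheaves on del Pezzo surfaces of degrees two and one which play the role of $M$ at the remaining primes?
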